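\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\per}{\mathrm{per}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\tr}{tr}

\title[Surface potentials below the exponent $3/2$]{Sharp Lieb-Thirring inequalities for surface potentials below the exponent $3/2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

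\begin{abstract}
We prove that, in every dimension, the Lieb-Thirring inequality for potentials supported on a hyperplane holds with the semi-classical constant in a range of exponents which extends below $3/2$. We obtain the same conclusion for ordinary Schr\"odinger operators in dimensions three and higher.
\end{abstract}

\maketitle

\section{Introduction}

Let $L_{\gamma,d}$ be the smallest constant in the Lieb-Thirring inequality \cite{LT}
\begin{equation}\label{eq:lt}
\tr(-\Delta-V)_-^\gamma\leq L_{\gamma,d}\int_{\R^d}V(x)_+^{\gamma+d/2}\,dx\,,
\end{equation}
where $t_\pm:=\max\{0,\pm t\}$. By Weyl's law it is at least as large as the semi-classical constant
$$
L^\cl_{\gamma,d}:=(4\pi)^{-d/2}\,\frac{\Gamma(\gamma+1)}{\Gamma(\gamma+d/2+1)}\,,
$$
and Laptev and Weidl \cite{LW} showed that the two agree for $\gamma\geq3/2$. If $d=1$ they differ for all $1/2\leq\gamma<3/2$, and $L_{\gamma,1}$ is now known in this range \cite{HLT,RS,O1}. If $d\geq2$ they differ for $\gamma<1$ \cite{HR}, and they are conjectured to agree for $\gamma\geq1$ and $d\geq3$. To our knowledge, no sharp constant with $\gamma<3/2$ and $d\geq2$ has been found so far. More background can be found in \cite{FLW}.

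Frank and Laptev \cite{FL} proved an analog of \eqref{eq:lt} for potentials supported on a hyperplane in $\R^{d+1}$. By lifting with respect to the dimension they showed that its sharp constant is again the semi-classical one if $\gamma\geq 3/2$. This exponent is inherited from the one-dimensional inequality on which the lifting is based, and there it cannot be lowered.

Our main goal is to show that for surface potentials the exponent $3/2$ can nevertheless be lowered, in every dimension $d\geq1$. The method also applies to \eqref{eq:lt} if $d\geq3$. We do not find the optimal range of exponents, but we give bounds on how far it can extend.

The idea is to compare two estimates for the difference between the two sides of the semi-classical inequality. For $\gamma=3/2$ this difference is bounded from below by a quantity which measures how much the potential varies over one local wave length. On the other hand, the same quantity controls, scale by scale, the derivative of the difference with respect to $\gamma$. The strategy of spending a remainder term in order to pass below a critical exponent was used by Frank and Larson \cite{FLa} for the Laplacian on convex domains. In our setting the main task is to bound the error in Weyl's law uniformly over all potentials, without any regularity assumption.

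\section{Sharp constants for surface potentials}

\subsection{Main results}

Let $\R^{d+1}_+:=\{(x,y):x\in\R^d,\ y>0\}$ and let $H(v)$ be the self-adjoint operator in $L_2(\R^{d+1}_+)$ with quadratic form
$$
h_v[u]:=\iint_{\R^{d+1}_+}|\nabla u|^2\,dx\,dy-\int_{\R^d}v(x)|u(x,0)|^2\,dx\,,\qquad u\in H^1(\R^{d+1}_+)\,.
$$
We write $S_{\gamma,d}$ for the smallest constant such that
\begin{equation}\label{eq:surf}
\tr H(v)_-^\gamma\leq S_{\gamma,d}\int_{\R^d}v(x)^{2\gamma+d}\,dx
\end{equation}
for all $0\leq v\in L_{2\gamma+d}(\R^d)$. It is shown in \cite{FL} that $L^\cl_{\gamma,d}\leq S_{\gamma,d}<\infty$ for $\gamma>0$ and that $S_{\gamma,d}=L^\cl_{\gamma,d}$ for $\gamma\geq3/2$.

\begin{theorem}[\textbf{Sharp constants below $3/2$}]\label{main}
For every $d\geq1$ there is an $\epsilon_d>0$ such that $S_{\gamma,d}=L^\cl_{\gamma,d}$ for all $\gamma\geq3/2-\epsilon_d$.
\end{theorem}

The best earlier bound that we know of results from inserting the sharp matrix inequalities of \cite{RS,O2} into the argument of \cite{FL}. It reads
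$$
S_{\gamma,d}\leq2\left(\frac{2\gamma-1}{2\gamma+1}\right)^{\gamma-1/2}L^\cl_{\gamma,d}\,,\qquad1\leq\gamma<3/2\,,
$$
and the prefactor exceeds one throughout this range. Note that Theorem \ref{main} includes the case $d=1$, where the corresponding statement about \eqref{eq:lt} is false. In higher dimensions we have

\begin{theorem}[\textbf{Ordinary Schr\"odinger operators}]\label{main2}
For every $d\geq3$ there is an $\epsilon_d'>0$ such that $L_{\gamma,d}=L^\cl_{\gamma,d}$ for all $\gamma\geq3/2-\epsilon_d'$.
\end{theorem}

The next result limits the possible size of $\epsilon_d$.

\begin{proposition}\label{lower}
One has $S_{\gamma,d}>L^\cl_{\gamma,d}$ if $d=1$ and $0<\gamma\leq1.41$, and also if $d\geq2$ and $0<\gamma<1$.
\end{proposition}

Thus the number $\gamma_d:=\inf\{\gamma_0:\ S_{\gamma,d}=L^\cl_{\gamma,d}\text{ for all }\gamma\geq\gamma_0\}$ satisfies
$$
1.41\leq\gamma_1<3/2\qquad\text{and}\qquad1\leq\gamma_d<3/2\quad\text{if }d\geq2\,.
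$$
We have not been able to determine $\gamma_d$. In particular, whether $S_{1,d}=L^\cl_{1,d}$ for $d\geq2$ remains open, as does the Lieb-Thirring conjecture for $\gamma=1$ and $d\geq3$. We have not computed the numbers $\epsilon_d$ and $\epsilon_d'$ which our proofs produce.

Theorem \ref{main2} is proved in Section \ref{sec:schr} and Proposition \ref{lower} in Section \ref{sec:lower}.

\subsection{Extrapolation with respect to the exponent}\label{sec:extra}

Throughout, $c$ and $C$ are positive constants depending only on $d$, and $a\wedge b:=\min\{a,b\}$. For $n\in\Z$ we put
$$
\pi_n(t):=\min\{\max\{t,2^{n-1}\},2^{n+1}\}\,,\qquad\delta_hf:=f(\cdot+h)-f\,.
$$
For a bounded, compactly supported $v\geq0$ we define
\begin{align*}
\cD_\gamma(v)&:=L^\cl_{\gamma,d}\int_{\R^d}v^{2\gamma+d}\,dx-\tr H(v)_-^\gamma\,,\\
I_n(\gamma)&:=\cD_\gamma(v\wedge2^{n+1})-\cD_\gamma(v\wedge2^n)\,,\\
K_n(v)&:=2^{n(d+1)}\sup_{|h|\leq2^{-n}}\int_{\R^d}|\delta_h\pi_n(v)|^2\,dx\,.
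\end{align*}
The two estimates mentioned in the introduction hold for all such $v$ and read as follows.

\begin{proposition}\label{gain}
One has $\cD_{3/2}(v)\geq c\sum_{n\in\Z}K_n(v)$.
\end{proposition}

\begin{proposition}\label{loss}
If $0\leq\epsilon\leq1/4$ and $n\in\Z$, then
$$
\left|4^{n\epsilon}I_n(3/2-\epsilon)-I_n(3/2)\right|\leq C\epsilon K_n(v)\,.
$$
\end{proposition}

We prove them in Sections \ref{sec:gain} and \ref{sec:weyl}, respectively.

\begin{proof}[Proof of Theorem \ref{main}]
Let $\gamma=3/2-\epsilon$ with $0<\epsilon\leq1/4$. By approximation it suffices to show that $\cD_\gamma(v)\geq0$ for bounded, compactly supported $v\geq0$. Put $s_n:=\cD_{3/2}(v\wedge2^{n+1})$. Both $s_n$ and $K_n(v)$ are bounded in $n$ and are $O(2^{n(d+3)})$ as $n\to-\infty$, so the series below converge. Since $K_j(v\wedge2^{n+1})=K_j(v)$ for $j\leq n$, Proposition \ref{gain} gives $s_n\geq c\sum_{j\leq n}K_j(v)$. Summing by parts we find
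$$
\sum_n4^{-n\epsilon}I_n(3/2)=(1-4^{-\epsilon})\sum_n4^{-n\epsilon}s_n\geq c\sum_j4^{-j\epsilon}K_j(v)\,.
$$
By \eqref{eq:surf}, $\cD_\gamma(v\wedge2^n)\to0$ as $n\to-\infty$. Hence Proposition \ref{loss} yields
$$
\cD_\gamma(v)=\sum_nI_n(\gamma)\geq(c-C\epsilon)\sum_n4^{-n\epsilon}K_n(v)\,,
$$
which is non-negative if $\epsilon\leq c/C$.
\end{proof}

\section{A remainder term for the exponent $3/2$}\label{sec:gain}

\subsection{Lifting and a gauge transformation}

We use the following theorem from \cite{LW}. If $\sigma\geq3/2$ and $W$ is a measurable family of non-negative compact operators in a separable Hilbert space, then
\begin{equation}\label{eq:lw}
\tr\left(-\frac{d^2}{dx^2}-W\right)_-^\sigma\leq L^\cl_{\sigma,1}\int_\R\tr W(x)^{\sigma+1/2}\,dx\,.
\end{equation}
From now on $\sigma:=1+d/2$. Applying \eqref{eq:lw} successively in $d-1$ of the variables, as in \cite[Sec.~2.2]{FL}, we obtain
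$$
\cD_{3/2}(v)\geq L^\cl_{3/2,d-1}\int_{\R^{d-1}}\cD_\sigma(v(\cdot,x'))\,dx'\,,
$$
where $\cD_\sigma$ refers to the half-plane. Any coordinate can be singled out here, and $2\sigma-1=d+1$. So Proposition \ref{gain} follows once we have shown that, for $v$ on $\R$,
\begin{equation}\label{eq:gain1}
\cD_\sigma(v)\geq c\sum_n2^{n(2\sigma-1)}\sup_{|h|\leq2^{-n}}\int_\R|\delta_h\pi_n(v)|^2\,dx\,.
\end{equation}

Let $-\tau_k$ be the negative eigenvalues of $H(v)$ in $L_2(\R^2_+)$. By Neumann bracketing there are finitely many. We choose real orthonormal eigenfunctions $u_k$ and form the vector-valued function $U:=(\tau_k^{(\sigma-1)/2}u_k)_k$. Independently of $v$,
\begin{equation}\label{eq:universal}
|U(x,y)|+y\,|\nabla U(x,y)|\leq Cy^{-\sigma}\,.
\end{equation}
Indeed, if $\sum c_k^2=1$, then $\sum c_ke^{t\tau_k}u_k$ solves the heat equation in $\R^2_+$ and has norm at most one for $t\leq0$. Interior estimates at $t=0$ give $\sum|\partial^\alpha u_k|^2\leq C_\alpha y^{-2-2|\alpha|}$. Since $\Delta u_k=\tau_ku_k$, we get $\sum\tau_k^{2l}|\partial^\alpha u_k|^2\leq C_{\alpha,l}\,y^{-2-2|\alpha|-4l}$ for all integers $l\geq0$, and \eqref{eq:universal} follows by H\"older's inequality.

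Let $\phi_v(y):=\sqrt{2v}\,e^{-vy}$ and $P_v:=(\cdot,\phi_v)\phi_v$ in $L_2(\R_+)$, and put
$$
\Psi(x):=\int_0^\infty\phi_{v(x)}U\,dy\,,\qquad
q(x):=\int_0^\infty|\partial_yU|^2\,dy-v|U(x,0)|^2+v^2|\Psi|^2\,.
$$
We claim that
\begin{equation}\label{eq:hardy}
q(x)\geq\int_0^\infty\frac{|\partial_yU+vU|^2}{1+4v^2y^2}\,dy\,.
\end{equation}
This is clear if $v=0$. For $v>0$ consider $b:=\partial_y+v$ on $H^1(\R_+)$. Then $bb^*=-\partial_y^2+v^2$ with a Dirichlet condition, and $1-P_v=b^*(bb^*)^{-1}b$. Hence
$$
q=\|bU\|^2-v^2\|(1-P_v)U\|^2=\left(bU,(1-v^2(bb^*)^{-1})\,bU\right),
$$
and \eqref{eq:hardy} follows because $(bb^*)^{-1}\leq((2y)^{-2}+v^2)^{-1}$ by Hardy's inequality.

Next, we fix $0\leq a\in C_0^\infty(1,2)$, $a\not\equiv0$, put $a_n(y):=2^{n/2}a(2^ny)$ and $b_n(y):=2^{n/2}a'(2^ny)$, and define
$$
X_n(x):=\int a_nU\,dy\,,\qquad Y_n(x):=\int b_nU\,dy\,,\qquad j_n:=X_n\cdot Y_n'-X_n'\cdot Y_n\,.
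$$
With $Z:=\{x:\ \sigma|\Psi|^2<\frac12L^\cl_{\sigma,1}v^{2\sigma-1}\}$ let
$$
e_n:=\int_{2^{-n}}^{2^{1-n}}\frac{|\partial_yU+vU|^2}{1+4v^2y^2}\,dy+2^{-n(2\sigma-1)}j_n^2
+1_{\{2^{n-1}<v\leq2^n\}}\left(q+1_Z\,v^{2\sigma+1}\right).
$$

\begin{lemma}\label{gauge}
One has $\sum_n\int_\R e_n\,dx\leq C\,\cD_\sigma(v)$.
\end{lemma}

\begin{proof}
The operators $A_n:=(\cdot,a_n)b_n-(\cdot,b_n)a_n$ in $L_2(\R_+)$ are skew-adjoint and have mutually orthogonal ranges. Moreover, $(\partial_xU,A_nU)=j_n$, and $\|A_nU\|^2\leq C_02^{n(2\sigma-1)}$ by \eqref{eq:universal}. Hence $\cA(x):=C_0^{-1}\sum_{|n|\leq N}2^{-n(2\sigma-1)}j_n(x)A_n$ satisfies
$$
2(\partial_xU,\cA U)-\|\cA U\|^2\geq C_0^{-1}\sum_{|n|\leq N}2^{-n(2\sigma-1)}j_n^2\,.
$$
Consider the operator $\tilde H:=-(\partial_x-\cA)^2-1_{Z^c}v^2P_v$ in $L_2(\R,L_2(\R_+))$, with quadratic form $\tilde h$. Conjugation with a unitary solution of $O'=\cA O$ removes $\cA$, so \eqref{eq:lw} applies to $\tilde H$. By convexity,
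$$
L^\cl_{\sigma,1}\int_{Z^c}v^{2\sigma+1}\,dx\geq\sum_k\tilde h[u_k]_-^\sigma
\geq\sum_k\tau_k^\sigma+\sigma\sum_k\tau_k^{\sigma-1}\left(h_v[u_k]-\tilde h[u_k]\right).
$$
This can be rewritten as
$$
\cD_\sigma(v)\geq\int_Z\left(L^\cl_{\sigma,1}v^{2\sigma+1}-\sigma v^2|\Psi|^2\right)dx
+\sigma\int_\R\left(q+2(\partial_xU,\cA U)-\|\cA U\|^2\right)dx\,.
$$
It remains to use the definition of $Z$ and \eqref{eq:hardy}, and to let $N\to\infty$.
\end{proof}

\subsection{Proof of Proposition \ref{gain}}

We first show that $e_0$ controls the variation of $v$.

\begin{lemma}\label{pair}
There is an $h_0\in(0,1)$, depending only on $d$, such that for almost all $x,x'$ with $1/2<v(x)\leq1$, $v(x')\leq1$ and $|x-x'|\leq h_0$,
$$
|v(x)-v(x')|^2\leq C\left(e_0(x)+e_0(x')+\int_{x-h_0}^{x+h_0}e_0\,dt\right).
$$
\end{lemma}

\begin{proof}
We drop the index $0$ from $e,X,Y,j$. We may assume that $e(x)$ is smaller than a constant of our choice, since otherwise there is nothing to prove. Then $x\notin Z$, so $|\Psi(x)|\geq c$, and $q(x)$ is small. Variation of constants and \eqref{eq:hardy} give
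$$
|U(x,y)-e^{-v(x)y}U(x,0)|\leq C(1+y)\sqrt{q(x)}\,.
$$
Hence $|U(x,0)|\geq c$ and then $|X(x)|\geq c$. By \eqref{eq:universal} the functions $X$, $Y$ and $X'$ are bounded by $C$, so we can choose $h_0$ such that $|X|\geq c$ on $[x-h_0,x+h_0]$.

On this interval let $\theta:=X\cdot Y/|X|^2$ and $Y^\perp:=Y-\theta X$, so that $|\theta|\leq C_1$. Since $Y-vX=-\int a\,(\partial_yU+vU)\,dy$, we have
$$
|Y^\perp|^2+(\theta-v)^2|X|^2=|Y-vX|^2\leq C(1+v)^2e\,.
$$
Thus $|\theta-v|^2\leq Ce$ at $x$ and at $x'$. Moreover, $|Y^\perp|^2\leq Ce$ on the whole interval. This is clear where $v\leq2C_1+1$. Elsewhere $v-\theta\geq(1+v)/2$, so $e\geq c$, while $|Y^\perp|\leq C$. Finally, differentiation gives
$$
\theta'\,|X|^2=j+2X'\cdot Y^\perp\,.
$$
Therefore $|\theta'|^2\leq Ce$, and the lemma follows.
\end{proof}

Let $Q_n$ be the supremum over $|h|\leq h_02^{-n}$ of the integral of $|\delta_hv|^2$ over the set where $2^{n-1}<\max\{v,v(\cdot+h)\}\leq2^n$. Lemma \ref{pair} gives $Q_0\leq C\int e_0\,dx$. Replacing $v$ by $2^{-n}v(2^{-n}\cdot)$ turns $e_0$ into $2^{-n(2\sigma+1)}e_n(2^{-n}\cdot)$, so by Lemma \ref{gauge}
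$$
\sum_n2^{n(2\sigma-1)}Q_n\leq C\,\cD_\sigma(v)\,.
$$
Put $z_n:=\min\{\max\{v,2^{n-1}\},2^n\}$ and $k_n:=\sup_{|h|\leq h_02^{-n-1}}\|\delta_hz_n\|^2$. Suppose that $\delta_hz_n(x)\neq0$. Then either $2^{n-1}<\max\{v(x),v(x+h)\}\leq2^{n+1}$, or else $|\delta_hz_{n+1}(x)|=2^n\geq2|\delta_hz_n(x)|$. Since $\|\delta_hz_{n+1}\|\leq2\|\delta_{h/2}z_{n+1}\|$, we infer that
$$
k_n\leq Q_n+Q_{n+1}+k_{n+1}\,.
$$
As $k_n=0$ for large $n$, this gives $k_n\leq2\sum_{l\geq n}Q_l$ and hence $\sum_n2^{n(2\sigma-1)}k_n\leq C\cD_\sigma(v)$. Now $\pi_n(v)=z_n+z_{n+1}-2^n$, and a shift of length at most $2^{-n}$ is composed of a bounded number of shifts of length at most $h_02^{-n-2}$. This proves \eqref{eq:gain1} and Proposition~\ref{gain}.\qed

\section{The error in Weyl's law}\label{sec:weyl}

\subsection{Statement of the result}

It is convenient to work with functions and operators which are periodic with respect to $\ell\Z^d$. No constant will depend on $\ell$. We write $\langle a\rangle$ for the mean of a periodic function. A periodic operator $X$ has Bloch fibres $X_k$, $k\in(-\pi/\ell,\pi/\ell)^d$, and its trace per unit volume is
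$$
\cT X:=(2\pi)^{-d}\int\tr X_k\,dk\,.
$$
For operators in $L_2(\R^d)$ with continuous kernel this is the mean of $X(x,x)$. It is cyclic and invariant under transposition of the kernel. We put $\|X\|_s:=(\cT|X|^s)^{1/s}$ and note that
\begin{equation}\label{eq:hs}
|X\phi(x)|\leq a(x)\|\phi\|\ \text{ for all }\phi\in L_2(\R^d)\qquad\text{implies}\qquad\|X\|_2^2\leq\langle a^2\rangle\,.
\end{equation}
Let $\cD^\per_\gamma(w):=L^\cl_{\gamma,d}\langle w^{2\gamma+d}\rangle-\cT H(w)_-^\gamma$.

\begin{theorem}\label{weyl}
Let $w$ be periodic and measurable with $1/2\leq w\leq2$, and let $K:=\sup_{|h|\leq1}\langle|\delta_hw|^2\rangle$. Then
$$
|\cD^\per_\gamma(w)|+|\partial_\gamma\cD^\per_\gamma(w)|\leq CK\qquad\text{for }5/4\leq\gamma\leq3/2\,.
$$
\end{theorem}

The proof works for $\gamma$ in any compact subset of $(1,\infty)$. Semi-classical error estimates for a fixed potential can be found in \cite{HR,Mi}, and an inequality with a gradient term and an almost semi-classical constant in \cite{N}. What matters here is that the main term is exact and that the error is linear in $K$.

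We fix a radial $0\leq\zeta\in C_0^\infty(\{|h|<1\})$ of integral one and put
$$
m:=\zeta*w\,,\qquad r:=w-m\,,\qquad V:=m^2\,,\qquad H_m:=-\Delta-V\quad\text{in }L_2(\R^d)\,.
$$
Then $1/2\leq m\leq2$ and $|\partial^\alpha m|\leq C_\alpha$. The distribution $\delta-\zeta$ is the divergence of an odd, integrable vector field supported in the unit ball. Convolving this field with $w$ we obtain a bounded $R$ with $r=\dv R$. Each of $r$, $R$ and $\partial^\alpha m$ with $\alpha\neq0$ is an integral of differences $\delta_hw$ with $|h|\leq1$, so
\begin{equation}\label{eq:moll}
\langle r^2\rangle+\langle|R|^2\rangle+\langle|\partial^\alpha m|^2\rangle\leq C_\alpha K\,.
\end{equation}

The spectral parameter will vary in
$$
\Omega:=\{z\neq0:\ |\arg(-z)|<\pi/3,\ \dist(z,[-4,0])>|z|/10\}\,.
$$
Let $\Gamma$ be the positively oriented boundary of the square with vertices $0$, $-3\pm3i$ and $-6$. For $0\neq z\in\Gamma$ the set $\Omega$ contains the ray $\{tz:t\geq1\}$ and the disc of radius $|z|/20$ around $z$. We fix an integer $N>1+d/4$ and abbreviate
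$$
G:=(H_m-z)^{-1},\qquad J:=(H_m+5)^{-N},\qquad\eta:=|z|\,,\qquad\Lambda:=\ln(20/\eta)\,,
$$
where $\Lambda$ is used only for $\eta\leq7$. Both $H_m$ and $H(w)$ are bounded from below by $-4$, so their resolvents have norm at most $10/\eta$ in $\Omega$.

\subsection{A bound on singular values}

For a periodic operator $X$ let
$$
\cN(X):=\inf\{\|X_1\|_1+\|X_2\|_2^2:\ X=X_1+X_2\}\,.
$$
This quantity is invariant under transposition and subadditive up to a factor of two. It grows at most by a constant factor if $X$ is multiplied by operators of norm at most $C$. If $\|Y\|\leq C$, $\|Y\|_2<\infty$ and $Y=Y_1+Y_2$, then $\|Y\|_2^2\leq C\|Y_1\|_1+\|Y\|_2\|Y_2\|_2$. Thus $\|Y\|_2^2\leq C\cN(Y)$ for such $Y$, and consequently
\begin{equation}\label{eq:pairing}
|\cT(XY)|\leq C\left(\cN(X)+\cN(Y)\right).
\end{equation}
For a periodic operator $T$ we denote by $[T]$ the infimum of $\langle a^2\rangle$ over all periodic $a$ such that $|Tu(x)|\leq a(x)\|u\|_{C^2(\R^d)}$ for all $u\in H^{2N}(\R^d)$. By \eqref{eq:hs} and Sobolev's theorem, $\|TJ\|_2^2\leq C[T]$. Hence $\cN(TGJ)\leq C\eta^{-2}[T]$. The following lemma saves almost a full power of $\eta$.

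\begin{lemma}\label{singular}
If $z\in\Omega$ and $\eta\leq7$, then $\cN(TGJ)\leq C\Lambda\eta^{-1}(K+[T])$.
\end{lemma}

\begin{proof}
We begin with an estimate of Morawetz type \cite{Mo}. For $u\in H^2(\R^d)$,
\begin{equation}\label{eq:morawetz}
\sup_{x_0}\int_{|x-x_0|<1}|u|^2\,dx\leq C\left(\|H_mu\|+\||\nabla V|u\|\right)\|u\|_{H^1}\,.
\end{equation}
To see this, let $f:=(\rho^2+|x-x_0|^2)^{1/2}$ and $\theta:=\rho^2f^{-3}$. Integration by parts gives
\begin{gather*}
\re(H_mu,2\nabla f\cdot\nabla u+u\Delta f)=\int\Big(2\nabla^2f(\nabla u,\nabla\bar u)+\big(\nabla f\cdot\nabla V-\tfrac12\Delta^2f\big)|u|^2\Big)dx\,,\\
\int\theta|\nabla u|^2\,dx=\re(H_mu,\theta u)+\int\big(\theta V+\tfrac12\Delta\theta\big)|u|^2\,dx\,.
\end{gather*}
We have $\nabla^2f\geq\theta$, $|\Delta^2f|+|\Delta\theta|\leq C\rho^{-2}\theta$ and $V\geq1/4$. So \eqref{eq:morawetz} follows by fixing a large $\rho$.

Let $X:=|\nabla V|GJ$ and let $E_s$, $s\geq1$, be the spectral projection of $|X|$ for $[0,s]$. If $u=GJE_s\phi$ with $\|\phi\|=1$, then
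$$
\|u\|_{H^1}\leq C/\eta\,,\qquad\||\nabla V|u\|\leq s\,,\qquad\|H_mu\|_{H^{2N}}=\|J(1+zG)E_s\phi\|_{H^{2N}}\leq C\,.
$$
By \eqref{eq:morawetz} and interior elliptic regularity, $\|u\|_{C^2}^2\leq Cs/\eta$. Therefore \eqref{eq:hs} gives
\begin{equation}\label{eq:good}
\|TGJE_s\|_2^2\leq Cs\eta^{-1}[T]\,.
\end{equation}
For $T=|\nabla V|$ this shows that $s^2\,\cT(E_{2s}-E_s)\leq\|XE_{2s}\|_2^2\leq CsK/\eta$. For general $T$ we conclude that
$$
\|TGJ(E_{2s}-E_s)\|_1\leq\|TGJE_{2s}\|_2\,\|E_{2s}-E_s\|_2\leq C\eta^{-1}\sqrt{K[T]}\,.
$$
Since $\|X\|\leq C/\eta$, the projection $1-E_1$ is a sum of at most $C\Lambda$ such differences. Together with \eqref{eq:good} for $s=1$ this proves the lemma.
\end{proof}

\subsection{A local sum rule}

Next we treat $H_m$. The argument rests on a weighted version of the commutator identities used by Harrell and Stubbe \cite{HS,S1}; see \cite{S2} for an application of such identities to $H(v)$. In the rest of the proof of Theorem \ref{weyl} we put $n:=4N+3$.

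\begin{lemma}\label{sumrule}
For $0\neq z\in\Gamma$,
$$
\left|\cT G^n-\left\langle\int_{\R^d}(|\xi|^2-V-z)^{-n}\frac{d\xi}{(2\pi)^d}\right\rangle\right|+|\cT(mrG^{n+1})|\leq CK\Lambda\eta^{-n-1}\,.
$$
\end{lemma}

\begin{proof}
\emph{Step 1. An identity.} Let $z\in\Omega$, let $g$ be smooth and periodic, and put $p_\mu:=-i\partial_\mu$ and $A_\mu:=\frac12(gp_\mu+p_\mu g)$. The kernel of $[x_\mu,A_\mu G^n]$ vanishes on the diagonal. Since $[x_\mu,A_\mu]=ig$ and $[x_\mu,G]=-2iGp_\mu G$, this means that
$$
d\,\cT(gG^n)=2\sum\cT(A_\mu G^kp_\mu G^l)\,,
$$
with summation over $\mu$ and over $k,l\geq1$ with $k+l=n+1$. By cyclicity,
\begin{multline*}
\cT(A_\mu G^kp_\mu G^l)+\cT(A_\mu G^lp_\mu G^k)\\
=\cT\big((A_\mu p_\mu+p_\mu A_\mu)G^{n+1}\big)+\cT\big([A_\mu,G^k][p_\mu,G^l]\big)\,.
\end{multline*}
Moreover, $\sum_\mu(A_\mu p_\mu+p_\mu A_\mu)=gp^2+p^2g+\frac12\Delta g$ and $p^2G=1+(V+z)G$. We arrive at
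\begin{equation}\label{eq:ward}
(d-2n)\,\cT(gG^n)-2n\,\cT\big(g(V+z)G^{n+1}\big)=\cE(g,z)\,,
\end{equation}
where
$$
\cE(g,z):=\frac n2\,\cT\big((\Delta g)G^{n+1}\big)+\sum\cT\big([A_\mu,G^k][p_\mu,G^l]\big)\,.
$$

\emph{Step 2. The error terms.} Let $g$ be a function of $V$ whose $C^3$ norm on $[1/4,4]$ is at most $C$, and let $F$ be a bounded periodic vector field with bounded divergence and $\langle|F|^2\rangle\leq CK$. We claim that
\begin{equation}\label{eq:errors}
|\cE(g,z)|+(1+\eta^{-1})\big|\cT\big((\dv F)G^{n+1}\big)\big|\leq CK
\begin{cases}\Lambda\eta^{-n-2}&\text{if }\eta\leq7\,,\\ \eta^{d/2-n-1}&\text{if }\eta>7\,.\end{cases}
\end{equation}
We have $\cT((\dv F)G^{n+1})=-i\sum_\mu\cT(F_\mu[p_\mu,G^{n+1}])$, and $\Delta g$ is of the form $\dv F$. After expanding the commutators, all terms have the form
$$
\cT\big(MG^a[p_\mu,G]G^b\big)
$$
with either $M=F_\mu$ and $a+b=n$, or $M=[A_\mu,G]$ and $a+b=n-1$. All factors equal their transposes, so we may assume that $a\geq b$, and hence $a\geq2N+1$. Now $[A_\mu,G]=G[H_m,A_\mu]G$, where $T=[H_m,A_\mu]$ is a differential operator of order two with $[T]\leq CK$, by \eqref{eq:moll}. The same is true with $p_\mu$ in place of $A_\mu$.

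Let $\eta\leq7$. By Lemma \ref{singular} and transposition, each of the operators
$$
F_\mu GJ\,,\qquad\eta\,[A_\mu,G]J\,,\qquad\eta\,J[p_\mu,G]
$$
satisfies $\cN(\cdot)\leq CK\Lambda/\eta$, and the last one has norm at most $C$ and finite $\|\cdot\|_2$. Also $\|J^{-2}G^k\|\leq C\eta^{-k}$ for $2N\leq k\leq n$. So \eqref{eq:pairing} bounds the terms of the first kind by $CK\Lambda\eta^{-n-1}$ and those of the second kind by $CK\Lambda\eta^{-n-2}$.

Let $\eta>7$. The Gagliardo-Nirenberg inequality gives $\|G^{N+1}\phi\|_{C^j}\leq C\eta^{j/2+d/4-N-1}\|\phi\|$ for $j\leq2$. By \eqref{eq:hs}, each of $F_\mu G^{N+1}$, $[A_\mu,G]G^N$ and $G^N[p_\mu,G]$ satisfies $\|\cdot\|_2\leq C\sqrt K\,\eta^{d/4-N-1}$. Estimating the remaining $n-1-2N$ resolvents in norm, we obtain \eqref{eq:errors}.

\emph{Step 3. Integration along a ray.} Let $\alpha:=n-d/2$. The $\xi$-integral in the lemma equals $c_n(-z-V)^{-\alpha}$ with a constant $c_n$. Fix $0\neq z_0\in\Gamma$ and put, for $z=tz_0$ with $t\geq1$,
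$$
g_z:=(-z_0-V)^{-\alpha}(-z-V)^{\alpha-1}\,,\qquad\Phi(z):=\cT\big((-z-V)g_zG^n\big)\,.
$$
Then $\Phi(z_0)=\cT G(z_0)^n$, and \eqref{eq:ward} says that $\Phi'(z)=\frac12\cE(g_z,z)$. The bounds $1\leq(4\pi t)^{d/2}e^{-tH_m}(x,x)\leq e^{4t}$ imply that $G^n(x,x)=c_n(-z)^{-\alpha}+O(\eta^{-\alpha-1})$ for large $\eta$. Hence $\Phi(z)\to c_n\langle(-z_0-V)^{-\alpha}\rangle$ as $z\to\infty$. Since $|z+V|$ is comparable to $1+\eta$ in $\Omega$, Step 2 applies to $(1+\eta)^{1-\alpha}g_z$. Thus $|\Phi'(z)|$ is at most $CK\Lambda\eta^{-n-2}$ for $\eta\leq7$ and at most $CK\eta^{-2}$ for $\eta>7$. Integrating, we obtain the first bound of the lemma.

For the second one we write $mr=\dv(mR)-\nabla m\cdot R$ and use \eqref{eq:errors}, \eqref{eq:moll} and $|G^{n+1}(x,x)|\leq C\eta^{-n-1}$.
\end{proof}

By the residue theorem there is a smooth function $\beta$ on $(1,\infty)$ such that for all $E\geq-4$
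\begin{align*}
E_-^\gamma&=\beta(\gamma)\int_\Gamma(-z)^{\gamma+n-1}(E-z)^{-n}\,dz\,,\\
-\gamma E_-^{\gamma-1}&=n\beta(\gamma)\int_\Gamma(-z)^{\gamma+n-1}(E-z)^{-n-1}\,dz\,.
\end{align*}
Moreover, for smooth $f$ we have $\langle f(w)-f(m)\rangle=-\langle f''(m)\nabla m\cdot R\rangle+O(\langle r^2\rangle)=O(K)$. Since $\eta^{\gamma-2}$ times any power of $\Lambda$ is integrable over $\Gamma$, Lemma \ref{sumrule} yields
\begin{equation}\label{eq:smooth}
\cT(H_m)_-^\gamma-L^\cl_{\gamma,d}\langle w^{2\gamma+d}\rangle=O(K)\,,\qquad\cT\big(mr(H_m)_-^{\gamma-1}\big)=O(K)\,,
\end{equation}
uniformly for $5/4\leq\gamma\leq3/2$, and the same bounds for the derivatives with respect to $\gamma$.

\subsection{Proof of Theorem \ref{weyl}}\label{sec:det}

We compare $H(w)$ with $H_m$ by means of a perturbation determinant.

\emph{Step 1. The determinant.} For $\re z<0$ and $|z|<7$ let $\omega:=\sqrt{-\Delta-z}$. Then $\re(\omega+m)\geq1/2$ and, as operators from $H^1$ to $H^{-1}$,
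$$
(\omega+m)(\omega-w)=H_m-z+B\,,\qquad B:=[m,\omega]-(\omega+m)r\,.
$$
Let $\Pi$ be the spectral projection of $H_m$ for $(-\infty,E_0]$ and put $G^\perp:=(1-\Pi)G$. We have $\|B\|_{L_2\to H^{-1}}\leq C$ and $\|G^\perp\|_{H^{-1}\to L_2}\leq CE_0^{-1/2}$, and we fix $E_0\geq1$ such that $BG^\perp$ has norm at most $1/2$ in $H^{-1}$. With $\tilde T:=(1+BG^\perp)^{-1}BG\Pi$ we obtain
\begin{equation}\label{eq:factor}
(\omega+m)(\omega-w)=(1+BG^\perp)(1+\tilde T)(H_m-z)\,.
\end{equation}
The fibres of $T:=\Pi\tilde T$ have finite rank, and we set $\Delta_k(z):=\det(1+T_k)=\det(1+\tilde T_k)$.

Let $\iota$ denote the restriction to $\{y=0\}$. The extension $f\mapsto e^{-y\omega}f$ shows that
\begin{equation}\label{eq:poisson}
(\omega-w)^{-1}=\iota\,(H(w)-z)^{-1}\iota^*
\end{equation}
off the spectrum, and in each fibre it identifies $\ker(\omega-w)$ with $\ker(H(w)-z)$, as in \cite[Lemma 3.4]{FL}. Since $\partial_z\omega<0$ for real $z$, the family $\omega-w$ has no Jordan chains. We now use the theorem of Gohberg and Sigal \cite{GS}: the number of zeros minus the number of poles of a finitely meromorphic Fredholm family is additive under products, and it equals the order of the determinant when the latter exists. By \eqref{eq:factor}, the order of $\Delta_k$ at $z$ is therefore
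\begin{equation}\label{eq:order}
\dim\ker(H(w)_k-z)-\dim\ker((H_m)_k-z)\,.
\end{equation}

\emph{Step 2. Estimates.} Let $z\in\Omega$ with $\eta<7$. By \eqref{eq:moll} one has $|[m,e^{t\Delta}]u|\leq a_t\|u\|_{C^1}$ with $\langle a_t^2\rangle\leq CK\min\{t,t^2\}$. (For $t\leq1$, subtract $u(x)$ from $u(x+h)$ under the convolution integral and use $\langle|e^{t\Delta}m-m|^2\rangle\leq CKt^2$.) Since
$$
\omega=\frac1{2\sqrt\pi}\int_0^\infty\big(1-e^{tz}e^{t\Delta}\big)\,t^{-3/2}\,dt
$$
and $\re z\leq-\eta/2$, it follows that
$$
\big[[m,\omega]\big]\leq CK\Lambda^2\,,\qquad[r]+[r(\omega+m)]\leq CK\,.
$$
The operators $J^{-1}\Pi$ and $\Pi(1+BG^\perp)^{-1}(\omega+m)$ have norm at most $C$, so Lemma \ref{singular} gives $\cN(T)\leq CK\Lambda^3/\eta$.

By \eqref{eq:poisson}, $(\omega-w)^{-1}$ has norm at most $C/\eta$ in $L_2$, and hence also from $L_2$ to $H^1$. So by \eqref{eq:factor} every eigenvalue $\lambda$ of $T_k$ satisfies $|1+\lambda|\geq c\eta$, and therefore
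$$
\big|\ln|1+\lambda|-\re\lambda\big|\leq C\Lambda\,\frac{|\lambda|^2}{1+|\lambda|}\,.
$$
The function $t^2/(1+t)$ is convex, increasing and at most $\min\{t,t^2\}$. The majorization inequalities of Weyl and Ky Fan \cite[Ch.~1]{Si} now give
\begin{equation}\label{eq:det}
\left|(2\pi)^{-d}\int\ln|\Delta_k(z)|\,dk-\re\cT T\right|\leq C\Lambda\,\cN(T)\leq CK\Lambda^4/\eta\,.
\end{equation}

It remains to evaluate $\cT T$. Because $\|\Pi B\|_2^2+\|(1-\Delta)^{-1/2}B\Pi\|_2^2\leq CK\Lambda^2$, omitting the factor $(1+BG^\perp)^{-1}=1-BG^\perp(1+BG^\perp)^{-1}$ gives
$$
\cT T=\cT\big([m,\omega]G\Pi\big)-\cT\big(r\Pi G(\omega+m)\big)+O(K\Lambda^2/\eta)\,.
$$
The first term changes sign under transposition and hence vanishes. In the second one we insert
$$
G(\omega+m)=2Gm+\big(1-G[m,\omega]\big)(\omega+m)^{-1}\,.
$$
The commutator contributes at most $2\|r\Pi\|_2\|G\|\,\|\Pi[m,\omega]\|_2\leq CK\Lambda/\eta$. Thus
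\begin{equation}\label{eq:trace}
\cT T=-\Theta(z)+O(K\Lambda^2/\eta)\,,\qquad\Theta(z):=2\cT(mrG\Pi)+\cT\big(r\Pi(\omega+m)^{-1}\big)\,.
\end{equation}

\emph{Step 3. Contour integration.} The function
$$
\psi(z):=(2\pi)^{-d}\int\ln|\Delta_k(z)|\,dk+\re\Theta(z)
$$
is harmonic in $\Omega\cap\{|z|<7\}$, and $|\psi|\leq CK\Lambda^4/\eta$ by \eqref{eq:det} and \eqref{eq:trace}. Hence $|\nabla\psi|\leq CK\Lambda^4\eta^{-2}$ on $\Gamma$. On the other hand, \eqref{eq:order} and the residue theorem yield
$$
\frac1{\pi i}\int_\Gamma(-z)^\gamma\,\partial_z\psi\,dz=\cT H(w)_-^\gamma-\cT(H_m)_-^\gamma-2\gamma\,\cT\big(mr(H_m)_-^{\gamma-1}\big)\,.
$$
The vertex $z=0$ causes no difficulty. Indeed, for $k\neq0$ the function $\Delta_k$ is meromorphic near $0$, and the second term of $\Theta$ is analytic and bounded for $\re z<0$. The integrations over $k$ and $z$ may be interchanged since, for fixed $\ell$, one has $\ln|\Delta_k|=O(\Lambda)$ and hence $\Delta_k'/\Delta_k=O(\Lambda/\eta)$, uniformly in $k$.

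The left side and its derivative with respect to $\gamma$ are $O(K)$. Together with \eqref{eq:smooth} this proves Theorem \ref{weyl}.\qed

\subsection{Proof of Proposition \ref{loss}}\label{sec:cut}

We need one more observation, which allows us to change the potential away from the support of a weight.

\begin{lemma}\label{local}
Let $0\leq v,v'\leq2$ and $\chi$ be periodic, with $\chi$ real and Lipschitz, and let $\tau\geq0$. Then
$$
\big|\cT\chi^2(H(v)+\tau)_--\cT\chi^2(H(v')+\tau)_-\big|\leq C\big\langle|\nabla\chi|^2+\chi^2|v-v'|\big\rangle\,.
$$
\end{lemma}

\begin{proof}
Every $u$ in the negative spectral subspace of $H(v')$ satisfies
$$
|u(x,y)|\leq C(1+y)^{-(d+1)/2}\|u\|\,.
$$
For $y\geq1$ this follows from the interior estimate for the heat equation, as in \eqref{eq:universal}. For $y\leq1$ write $u=e^{-H(v')}\tilde u$ with $\|\tilde u\|\leq\|u\|$, and use that $e^{-H(v')}$ is dominated by $e^{-H(2)}$, which maps $L_2$ to $L_\infty$. So the kernel of the negative spectral projection is at most $C(1+y)^{-d-1}$ on the diagonal.

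Let $u_j$ be orthonormal eigenfunctions of $H(v')_k$ for the eigenvalues $E_j<-\tau$. Then, with integrals over one cell,
\begin{multline*}
\tr\chi(H(v)_k+\tau)_-\chi\geq-\sum_j\left(h_v[\chi u_j]+\tau\|\chi u_j\|^2\right)\\
=\sum_j\left(|E_j+\tau|\,\|\chi u_j\|^2-\|u_j\nabla\chi\|^2+\int\chi^2(v-v')|u_j(x,0)|^2\,dx\right).
\end{multline*}
We integrate over $k$, use the bound on the kernel, and then interchange $v$ and $v'$.
\end{proof}

Let first $v\geq0$ be periodic, let $w:=\pi_0(v)$, and define $K$, $m$, $r$ as before. We choose smooth functions $\chi_1,\chi_2$ of $m$ with $\chi_1^2+\chi_2^2=1$, such that $\chi_1=0$ where $m\geq7/8$ and $\chi_2=0$ where $m\leq5/8$. Then $\langle|\nabla\chi_i|^2\rangle\leq CK$. We apply Lemma \ref{local} with $\chi_1$ to the pairs $(v\wedge2,v\wedge1)$ and $(w,w\wedge1)$, and with $\chi_2$ to the pairs $(v\wedge2,w)$ and $(v\wedge1,w\wedge1)$. In each case, $|r|\geq1/8$ at every point where the weight is non-zero and the two potentials differ. By \eqref{eq:moll} we obtain
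$$
\big|\cT\big(f(H(v\wedge2))-f(H(v\wedge1))-f(H(w))+f(H(w\wedge1))\big)\big|\leq CK
$$
for $f(E)=(E+\tau)_-$. The same bound follows for $f(E)=\partial_\gamma E_-^\gamma$, since
$$
E_-^\gamma=\gamma(\gamma-1)\int_0^4(E+\tau)_-\,\tau^{\gamma-2}\,d\tau\,,\qquad E\geq-4\,.
$$
The corresponding combination of the semi-classical terms vanishes identically. Hence Theorem \ref{weyl}, applied to $w$ and to $w\wedge1$, gives
\begin{equation}\label{eq:incr}
\big|\partial_\gamma\big(\cD^\per_\gamma(v\wedge2)-\cD^\per_\gamma(v\wedge1)\big)\big|\leq CK\,,\qquad5/4\leq\gamma\leq3/2\,.
\end{equation}

Now let $0\leq v\leq2$ have compact support, and let $v^\ell$ be its periodization with a large period $\ell$. Then $\ell^dK=K_0(v)$ and $\ell^d\cD^\per_\gamma(v^\ell)\to\cD_\gamma(v)$ as $\ell\to\infty$. To see the latter, take a partition of unity on the scale $\ell$ and use the computation in Lemma \ref{local} to compare $H(v^\ell)_k$ with $H(v)$ near the support of $v$ and with $H(0)_k$ elsewhere. By Neumann bracketing the number of negative eigenvalues is bounded independently of $\ell$ and $k$, so the error is $O(\ell^{-2})$.

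Integrating \eqref{eq:incr} with respect to $\gamma$ and letting $\ell\to\infty$, we obtain Proposition \ref{loss} for $n=0$. The general case follows by applying this to $2^{-n}v(2^{-n}\cdot)$.\qed

\section{Ordinary Schr\"odinger operators}\label{sec:schr}

\begin{proof}[Proof of Theorem \ref{main2}]
We replace $H(v)$ everywhere by $-\Delta-v^2$ in $L_2(\R^d)$. This operator has the same scaling and the same semi-classical term, so by Subsection \ref{sec:extra} it suffices to check the two propositions stated there.

The proof of Proposition \ref{loss} only becomes simpler. In Subsection \ref{sec:det} we have $-\Delta-w^2=H_m+B$ with $B=-2mr-r^2$. The left side of \eqref{eq:factor} is now $-\Delta-w^2-z$, and \eqref{eq:trace} holds with $\Theta=2\cT(mrG\Pi)$. In Lemma \ref{local} the kernel bound follows from domination by $e^{\Delta+4}$.

As before, Proposition \ref{gain} reduces to \eqref{eq:gain1}. Now $\sigma=1+d/2>2$, and we can extract a remainder from the monotonicity proof of Stubbe \cite{S1}. Let $\kappa:=\sigma+1/2$ and, for $1\leq\alpha\leq2$,
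$$
H:=-\frac{d^2}{dx^2}-\alpha v^2\,,\qquad F(\alpha):=\alpha^{-\kappa}\cD_\sigma(\sqrt\alpha\,v)\geq0\,.
$$
Put $f(E):=\sigma E_-^{\sigma-1}$ and $\rho(x):=f(H)(x,x)$. With the spectral measure $P$ of $H$, consider the finite symmetric measure $d\mu:=\|P(dE)\,\partial_x\,P(dE')\|_{\mathrm{HS}}^2$ on $\{\min\{E,E'\}<0\}$. A normalized eigenfunction $u$ with eigenvalue $E$ satisfies $(H-E)xu=-2u'$, and hence $4(u',(H-E)^{-1}u')=1$. Multiplying by $E_-^\sigma$, summing and symmetrizing, we get $\tr H_-^\sigma=2\iint\bar f\,d\mu$, where $\bar f$ is the mean of $f$ between $E$ and $E'$. By the Feynman-Hellmann formula,
$$
-\alpha^{\kappa+1}F'(\alpha)=\tr\big(-\partial_x^2f(H)\big)-\tfrac12\tr H_-^\sigma=\iint\left(\frac{f(E)+f(E')}2-\bar f\right)d\mu\,.
$$
Since $\sigma>2$, the integrand is at least $c\,(\sqrt{f(E)}-\sqrt{f(E')})^2$. Indeed, by homogeneity we may take $E=-1<E'$, and then the quotient is continuous and positive, with positive limits at $-1$ and at $\infty$. If $k$ is the kernel of $f(H)^{1/2}$, then $\sqrt{\rho(x)}=\|k(x,x+\cdot)\|$, and so
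$$
-F'(\alpha)\geq c\iint|(\partial_x+\partial_{x'})k(x,x')|^2\,dx\,dx'\geq c\,\|(\sqrt\rho)'\|^2\,.
$$
Hence there is an $\alpha\in[1,2]$ with $F(\alpha)+\|(\sqrt\rho)'\|^2\leq C\cD_\sigma(v)$.

For this $\alpha$ define $\tilde v\geq0$ by $\rho=\kappa L^\cl_{\sigma,1}(\alpha\tilde v^2)^{\kappa-1}$. Convexity and \eqref{eq:lw} for the potential $\alpha\tilde v^2$ give
$$
\tr H_-^\sigma+\alpha\int(\tilde v^2-v^2)\rho\,dx\leq L^\cl_{\sigma,1}\int(\alpha\tilde v^2)^\kappa\,dx\,,
$$
that is,
$$
F(\alpha)\geq L^\cl_{\sigma,1}\int\left(v^{2\kappa}-\tilde v^{2\kappa}-\kappa\tilde v^{2\kappa-2}(v^2-\tilde v^2)\right)dx\geq c\,\|v^\kappa-\tilde v^\kappa\|^2\,.
$$
Finally, $\|\delta_h\pi_n(v)\|\leq2\|\pi_n(v)-\pi_n(\tilde v)\|+|h|\,\|\pi_n(\tilde v)'\|$ and $2\sigma-1=2\kappa-2$. The intervals $[2^{n-1},2^{n+1}]$ have bounded overlap, so the sum in \eqref{eq:gain1} is at most
$$
C\left(\|v^\kappa-\tilde v^\kappa\|^2+\|(\tilde v^{\kappa-1})'\|^2\right)\leq C\,\cD_\sigma(v)\,.
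$$
This completes the proof.
\end{proof}

\section{Lower bounds on the exponent}\label{sec:lower}

In this section we prove Proposition \ref{lower}.

\subsection{A periodic perturbation}

Let $d=1$. We use the Peierls instability of the constant potential; see \cite{FGL} for the role of periodic potentials in \eqref{eq:lt}. If $S_{\gamma,1}=L^\cl_{\gamma,1}$, then cutting off to long intervals and Dirichlet bracketing show that $\cD^\per_\gamma(v)\geq0$ for $v=1+\epsilon\cos2x$.

Let $-\tau(k,\epsilon)$, $|k|<1$, be the lowest eigenvalue of $H(v)_k$. The trial function $e^{ikx-y}$ gives $\tau(k,\epsilon)\geq\tau(k,0)=1-k^2$. Second order perturbation theory for the zero eigenvalue of $\sqrt{-\partial_x^2+\tau}-v$ yields
$$
\tau(k,\epsilon)=1-k^2+\frac{\epsilon^2}2\sum_\pm\frac1{\sqrt{5\pm4k}-1}+o(\epsilon^2)\,.
$$
Also $\langle v^{2\gamma+1}\rangle=1+\frac12\gamma(2\gamma+1)\epsilon^2+o(\epsilon^2)$. By Fatou's lemma, $\cD^\per_\gamma(v)\geq0$ for small $\epsilon$ requires
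\begin{equation}\label{eq:peierls}
\int_{-1}^1\frac{d\nu(k)}{\sqrt{5+4k}-1}\leq\gamma\,,
\end{equation}
where $\nu$ is the probability measure proportional to $(1-k^2)^{\gamma-1}dk$. The integrand equals $(2+2k)^{-1}+(\sqrt{5+4k}+1)^{-1}$. So the integral is infinite for $\gamma\leq1$, and for $\gamma>1$ it is, by Jensen's inequality, at least
$$
\frac12+\frac1{4(\gamma-1)}+\frac1{\sqrt5+1}\,.
$$
For $\gamma\leq1.41$ this exceeds $1.418$, and \eqref{eq:peierls} fails.\qed

\subsection{The harmonic oscillator}

Let $d\geq2$, $0<\gamma<1$ and $\kappa:=\gamma+d/2$. Helffer and Robert \cite{HR} showed that there are a $c_\gamma>0$ and arbitrarily large $\mu$ with
\begin{equation}\label{eq:hr}
\tr(-\Delta+|x|^2-\mu)_-^\gamma\geq(1+c_\gamma\mu^{-1-\gamma})\,L^\cl_{\gamma,d}\int(\mu-|x|^2)_+^\kappa\,dx\,.
\end{equation}
We transfer this to $H(v)$. For positive Lipschitz $v$, the trial functions $\psi(x)\phi_{v(x)}(y)$ give
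$$
\tr H(v)_-^\gamma\geq\tr\left(-\Delta-v^2+\frac{|\nabla v|^2}{4v^2}\right)_-^\gamma.
$$
Let $\Phi(s):=e^s$ for $s\leq0$ and $\Phi(s):=s+(1+s)^{-2}$ for $s\geq0$. One checks that $\Phi-\frac14(1+s_-)(\Phi'/\Phi)^2\geq s$. Hence, for $\mu\geq1$, the potential defined by
$$
v(x)^2:=\mu^{1/3}\,\Phi\big(\mu^{-1/3}(\mu-|x|^2)\big)
$$
satisfies $v^2-|\nabla v|^2/(4v^2)\geq\mu-|x|^2$. So $\tr H(v)_-^\gamma$ is at least the left side of \eqref{eq:hr}. Since $\Phi(s)^\kappa-s^\kappa=O((1+s)^{\kappa-3})$ for $s\geq0$, we have
$$
\int v^{2\kappa}\,dx=\left(1+O\big((\mu^{-2}+\mu^{-2(\kappa+1)/3})\ln\mu\big)\right)\int(\mu-|x|^2)_+^\kappa\,dx\,.
$$
The error is $o(\mu^{-1-\gamma})$ because $\gamma<1\leq d-1$. Therefore $S_{\gamma,d}>L^\cl_{\gamma,d}$.\qed

\end{document}
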